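# Deterministic Truthful Combinatorial Auctions Beyond VCG: An Õ(m^{2/3}) Approximation with Polynomial Communication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic truthful auction for $n$ bidders with arbitrary monotone valuations over $m$ items. It uses polynomial communication and approximates the optimal welfare within $O((m\log(mn))^{2/3})$. The best previous ratio was $O(m/\log m)$, which is optimal both for maximal-in-range (VCG-based) mechanisms and for deterministic dominant-strategy mechanisms. Our result refutes, for general valuations, the conjecture that maximal-in-range mechanisms are optimal among deterministic truthful mechanisms.

## 1. Introduction

A mechanism is *truthful* if following its protocol is an ex-post Nash equilibrium. A central question of algorithmic mechanism design is how well deterministic truthful mechanisms can approximate welfare with polynomial communication. For general monotone valuations, the following was known.

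| Class | Approximation ratio |
|---|---|
| Algorithms without incentives | $O(\sqrt m)$, and $m^{1/2-\varepsilon}$ is impossible (see [NS06]) |
| Randomized truthful | $O(\sqrt m)$ [DNS06] |
| Deterministic maximal-in-range | $\Theta(m/\log m)$ [QW24], improving [HKMT04, DSS15] |
| Deterministic dominant-strategy | $m^{1-\varepsilon}$ is impossible [DRV22], sharpened to $\Theta(m/\log m)$ [Qiu26] |
| Deterministic truthful | $O(m/\log m)$ [QW24] |

Dobzinski, Ron and Vondrák [DRV22] call it a major open question whether the last row can be improved to $O(\sqrt m)$. The conjecture that maximal-in-range mechanisms are optimal, so that no improvement is possible, is recorded in [QW24, RTWZ24].

**Theorem.** Let all values lie in a publicly known finite set $\mathcal V\subset\mathbb R_{\ge0}$. There is a deterministic truthful mechanism for normalized monotone valuations with approximation ratio $O((m\log(mn))^{2/3})$ and communication $\mathrm{poly}(m,n,\log|\mathcal V|)$. It is individually rational, payments are nonnegative, and bidders who receive nothing pay nothing.

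With polynomially many bidders, this beats every polynomial-communication maximal-in-range mechanism by a polynomial factor. It also shows that the $m^{1-\varepsilon}$ lower bound of [DRV22] fails for ex-post truthfulness on the same domain. A polynomial gap between the two solution concepts was known for gross substitutes [Qiu26], where exact VCG is efficient, but not for general valuations.

We do not reach $O(\sqrt m)$. The theorem bounds communication only, not local computation, and we have not optimized constants.

### Overview

Fix a welfare target $P$ and post the price $P/z$ on each item. Selling $z$ items meets the target. As in [DNS06], the alternative is to sell all items to one bidder. A randomized mechanism tosses a coin to choose between the two. A deterministic mechanism must choose from the bids, which creates two problems.

**The sale should open only if it will succeed.** Its buyers must not control this decision. We compute a greedy allocation of about $z$ items among the first bidders. We use *this allocation as the seed* of a fixed pseudorandom partition of the other bidders. Demand in one part opens the sale to another part.

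If that part has too little demand, the partition is unbalanced. Only $O(\log(mn))$ seeds give unbalanced partitions. So the seed, itself an allocation of value more than $P$, lies on a short list that its own bidders cannot influence. We then run VCG over the list.

**A buyer may be almost indifferent between a cheap set and all the items.** Earlier buyers can tip his choice, so we cancel their offers and restart the sale after him. This may happen many times, so we make each restart write one bit: whether it occurred early or late in the sale.

A buyer gets an offer only if his bit would extend the description of a valuable backup allocation. After $\tilde O(z)$ restarts the description is complete, and we run VCG on the backup. Each restart wastes $O(zP)$ welfare. The ratio is therefore $\tilde O(z^2+m/z)$, and we take $z\approx m^{1/3}$.

Lemma 1 is a standard sampler argument (cf. [Zuc97]). Extracting randomness from the input appears in [GW02], and exploiting the compressibility of bad randomness appears in [CLMP25]. The three-group rule in Section 3.3 is in the spirit of the hat-guessing arguments of [AFG+05].

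## 2. Conventions

Let $M$ be the set of items. Write $g_i=v_i(M)$ and $g(B)=\max_{i\in B}g_i$, with $g(\emptyset)=0$. Let $\mathrm{top}(B)$ be the bidder attaining $g(B)$. Bidders are ordered by index, and "prefix" and "last" refer to this order. Ties are broken by fixed orders.

It suffices to construct a truthful direct mechanism and compute it by a deterministic blackboard protocol. Allow each bidder only those messages that are consistent with some valuation, given his earlier messages. A unilateral deviation then produces the transcript of some misreport.

For a family $\mathcal F$ of allocations and a number $c>0$, let $\mathrm{VCG}(\mathcal F,c)$ be the following auction among the bidders appearing in $\mathcal F$. Its outcomes are the allocations in $\mathcal F$, giving $M$ to one participant, and selling nothing. Selling nothing counts as value $c$ and wins ties. The auction picks an outcome of maximum value and charges Clarke payments. It is truthful when $\mathcal F$ and $c$ do not depend on its participants' reports.

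Put $\lambda=\lceil\log_2(mn+1)\rceil$. If $m<\lambda^2$, a second-price auction for $M$ proves the theorem. Otherwise set
$$z=\lceil (m/\lambda^2)^{1/3}\rceil,\quad L=200\lambda,\quad R=12z\lambda,\quad \theta=100z^2L,\quad T=100L\theta .$$

A *plan* is an allocation of at least $z$ and fewer than $2z$ items. Its *members* are the bidders who receive items.

**Lemma 1.** One can assign to each plan a partition of the bidders into six *classes* so that the following holds. For every $x\in[0,1]^n$ with $\sum_i x_i\ge T$, at most $L$ plans have a class $C$ with $\sum_{i\in C}x_i\le T/24$.

*Proof.* Choose all classes independently and uniformly. Call a plan bad for a $T$-element set $X$ of bidders if one of its classes contains at most $T/12$ elements of $X$. By the Chernoff bound, this has probability at most $6e^{-T/48}$. There are at most $2^{2z\lambda}$ plans. So the probability that some $X$ has $100\lambda$ bad plans is at most
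$$n^T\big(6\cdot2^{2z\lambda}e^{-T/48}\big)^{100\lambda}\le n^Te^{-100\lambda T/96}<1.$$
Fix partitions for which this does not happen.

Scale $x$ to have sum $T$. It is then the vector of marginals of a random $T$-element set $X$. By Markov's inequality, each plan in the statement is bad for $X$ with probability at least $1/2$. So there are at most $200\lambda$ such plans. ∎

These partitions are fixed and public.

## 3. The structure of a round

A *round* is a tuple $(A,E,Q,P)$. Here $A$ is a set of bidders, $E$ is a set of items with $|M\setminus E|\le120z$, and $Q,P>0$ satisfy $P/Q\in\{2,64\}$. Within a round, plans use only bidders of $A$ and items of $E$. Put $p=P/z$.

A bidder is *low* if $g_i\le P$ and *high* otherwise. A high bidder is *huge* if $g_i>3P$. A low bidder *wants* $S\subseteq E$ if $v_i(S)>p|S|$, which forces $0<|S|<z$.

### 3.1 Weights

A fractional allocation puts nonnegative mass on pairs $(i,S)$, with total mass at most 1 on each bidder and each item. Give each wanted pair the coefficient
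$$\tfrac1m\big\lfloor m(v_i(S)-p|S|)/P\big\rfloor\in[0,1].$$
Let $W(B)$ be the number of high bidders in $B$, plus the maximum total coefficient of a fractional allocation of wanted sets to the low bidders of $B$. Define
$$w(B)=W(B\setminus\{\mathrm{top}(B)\}),\qquad w^+(B)=\begin{cases}W(B)&\text{if $B$ contains a high bidder,}\\ w(B)&\text{otherwise.}\end{cases}$$
All three vanish on $\emptyset$. The following facts are immediate.

* **(W1)** All three functions are monotone, and $w\le w^+\le W\le w+1$. The function $W$ is subadditive. Adding one bidder raises each of $W$ and $w$ by at most 1.
* **(W2)** Suppose that all but $k$ bidders of $B$ are low and want no set disjoint from $X$. Then $W(B)\le k+|X|$.
* **(W3)** The weights depend on a high bidder only through the fact that he is high. Making a bidder high never decreases $W$ or $w^+$. If $i=\mathrm{top}(B)$, then changing $v_i$ without decreasing $g_i$ leaves $w$ unchanged on all subsets of $B$.

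Let $F_P(B)$ be the optimum over fractional allocations of $M$ to $B$ with coefficients $v_i(S)-P|S|/z$. It is monotone and subadditive in $B$, and nonincreasing in $P$. Moreover,
$$F_P(B)\le (W(B)+T)\max\{P,g(B)\},\qquad F_P(B)\ge P\,W(B)\ \text{ if all of $B$ is low}.\tag{1}$$
For the upper bound, each high bidder contributes at most $g(B)$. Low bidders' sets that meet $M\setminus E$ contribute at most $120zP$, and rounding loses at most $P$.

Let $\mathrm{pre}(B,t)$ be the shortest prefix of $B$ with $w\ge t$, or $B$ itself if there is none. Then $W(\mathrm{pre}(B,t))\le t+2$.

When $w(B)\ge T$, let $\Gamma(B)$ be the set of plans having a class $C$ with $w(B\cap C)<2\theta$. Then
$$|\Gamma(B)|\le L.\tag{2}$$
To see this, let $x_i$ be bidder $i$'s contribution to $W(B)$. Such a class has $\sum_{i\in C}x_i\le W(B\cap C)<2\theta+1\le T/24$, so Lemma 1 applies.

Finally, with $C$ ranging over all classes of all plans, put
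$$\mathrm{Reg}(B,t,s)=\mathrm{pre}(B,t)\cup\bigcup_C\mathrm{pre}(B\cap C,s),\qquad N_0=\mathrm{Reg}(A,2T,2\theta).$$
For $t\ge T$ and $s\le2\theta$, at most $6L$ classes contribute bidders outside $\mathrm{pre}(B,t)$, by (2). If $|J|\le2zL$, then by (W1) each prefix defining $\mathrm{Reg}(A\setminus J,T,\theta)$ lies inside the corresponding prefix defining $N_0$.

### 3.2 The list

A family of plans, with set of members $J$, is *self-supporting* if:

* **(S1)** it contains at most $L$ plans;
* **(S2)** $w(A\setminus J)+|J|\ge2T$;
* **(S3)** each of its plans has a class $C$ with $w^+((A\setminus J)\cap C)<\theta$.

These conditions do not involve the valuations of $J$. Let $\Sigma^*$ be the union of all self-supporting families, and let $J^*$ be its set of members.

The *list* $\Sigma$ is empty if $\mathrm{Reg}(A\setminus J^*,T,\theta)$ contains more than $R$ high bidders. Otherwise $\Sigma=\Sigma^*$. The list *fires* if one of its plans has value more than $Q$, or one of its members has $g_i>Q$.

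**Lemma 2.**

(a) If $\Sigma^*$ is nonempty, it is self-supporting. Also $\Sigma^*\subseteq\Gamma(B)$ whenever $B\subseteq A$ and $w(B)\ge T$.

(b) Changing the valuations of members of $\Sigma$ does not change $\Sigma$.

(c) Let $v'$ arise from $v$ by making a low bidder $i$ high. Suppose that at $v$ the set $N_0$ contains at most $R$ high bidders, and either $w(A)\ge2T$ or $i=\mathrm{top}(A)$. Then $\Sigma(v')\subseteq\Sigma(v)$.

*Proof.* (a) Consider the union of two self-supporting families, with members $J$. It satisfies (S3) by monotonicity. It satisfies (S2) because $w(A\setminus J)+|J|$ is nondecreasing in $J$. Since $|J|\le4zL\le T$, we have $w(A\setminus J)\ge T$. The union lies in $\Gamma(A\setminus J)$, so (2) gives (S1).

For the second claim, a class as in (S3) satisfies $w(B\cap C)<\theta+2zL\le2\theta$.

(b) Let $v'$ differ from $v$ only on $J^*(v)$. Then $\Sigma^*(v)$ is self-supporting at $v'$, so $\Sigma^*(v)\subseteq\Sigma^*(v')$. Hence the profiles differ only on $J^*(v')$, and the reverse inclusion follows in the same way. The test that empties the list ignores $J^*$.

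(c) A family that is self-supporting at $v'$ satisfies (S3) at $v$ by (W3). It satisfies (S2) at $v$ by (W1) if $w(A)\ge2T$, and by (W3) if $i=\mathrm{top}(A)$. The assumption on $N_0$ gives $\Sigma(v)=\Sigma^*(v)$. ∎

### 3.3 The seed and the three groups

Let $A_0=\mathrm{pre}(A,3z)$. Go through the low bidders of $A_0\setminus\{\mathrm{top}(A_0)\}$ in order. Give each a wanted set disjoint from the earlier sets, if he has one, and stop once at least $z$ items are taken. If this succeeds, the resulting plan is the *seed* $\sigma$. Its value exceeds $P$. If it fails, there are no groups.

Intersect the six classes of $\sigma$ with $A\setminus A_0$. Call the results $U_1,U_2,U_3$ (the *buyers*) and $D_1,D_2,D_3$ (the *reserves*). Group $q$ is $G_q=U_q\cup D_q$. Put $I_q=\mathrm{pre}(G_q,2T)$, and call the group *large* if $w(I_q)\ge2T$.

| Group | Condition | Informant |
|---|---|---|
| 1 | $G_3$ is large and $G_2$ is not | 3 |
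| 2 | $G_1$ is large and $G_3$ is not | 1 |
| 3 | $G_2$ is large | 2 |

If some group is large, at least one condition holds. Only the conditions of groups 2 and 3 can hold together.

Suppose that the informant $r$ of group $q$ is large. Put $\Gamma_q=\Gamma(I_r)$, which contains $\Sigma^*$ by Lemma 2(a). The *active* bidders of $G_q$ are those who are not members of a plan in $\Gamma_q$.

Let $E_q$ be $E$ minus the items used by plans in $\Gamma_q$. If $q=3$ and $G_1$ is large, also remove the items chosen in group 2's chain (defined below) before that chain reaches a high buyer. In all cases $|E\setminus E_q|\le2zL+4z$.

Group $q$ is *open* if:

1. its condition in the table holds;
2. every member of a plan in $\Gamma_q$ has $g_i\le Q$;
3. for each $q'\ne q$, the set $\mathrm{pre}(U_{q'},\theta)$ contains no high bidder.

By construction, **the active bidders of group $q$ influence neither its active set, nor $E_q$, nor whether it is open.**

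### 3.4 Backups and chains

Fix a group $q$ whose informant is large.

A *backup* is a possibly empty sequence $(d_1,S_1),\dots,(d_k,S_k)$ such that:

* $d_1<\dots<d_k$ are active reserves;
* the $S_i$ are disjoint subsets of $E_q$, with $1\le|S_i|\le z$ and $\sum_{i<k}|S_i|<3z$;
* the active reserves before $d_1$, and those strictly between any two consecutive $d_i$, have $W\le3zL$.

Being a backup does not depend on the valuations of $d_1,\dots,d_k$. A backup is *complete* if it uses at least $3z$ items. A backup, or a part of one, is *good* if each of its bidders $d_i$ is low and wants $S_i$.

Encode a pair by writing $d_i$, then $|S_i|$, then the items of $S_i$, with $\lambda$ bits for each number. The *code* of a backup is the concatenation of these encodings, which has fewer than $R$ bits. Pad the codes of complete backups with zeros to length $R$. Codes are uniquely decodable. A string is *viable* if it is a prefix of the code of a good backup. The empty string is viable.

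The *chain* of the group maintains a string $s$ and item sets $O,Y$, all initially empty. It goes through the active buyers in order. When it *reaches* buyer $j$, define the following.

* His free items are $E_q\setminus(O\cup Y)$. If $s$ is the code of a complete backup, that backup's items are removed as well.
* His *choice* $O_j$ maximizes $v_j(S)-p|S|$ over sets of at most $z$ free items. The maximum is $u_j$.
* His *label* $\ell_j$ is 0 if $|Y|<z$, and 1 otherwise.
* He is *tame* if $g_j\le\min\{2P+u_j,3P\}$.

The chain then proceeds as follows.

* If $j$ is low, add $O_j$ to $Y$. Stop if $|Y|\ge3z$.
* If $j$ is high and $|s|=R$, stop. We call $j$ the *closer*.
* If $j$ is high and tame and $|s|<R$, he is *absorbed*. Append $\ell_j$ to $s$, set $O=O_j$ and $Y=\emptyset$, and continue.
* Otherwise stop.

The chain also stops when it runs out of buyers.

**Lemma 3.**

(a) The prefix of $U_q$ ending at the last reached buyer has $W\le\theta/5$. So does the prefix of $D_q$ ending at the last bidder of any backup.

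(b) Suppose that the active reserves are all low and have $W>\theta/5$. Then every viable string shorter than $R$ has a viable one-bit extension.

*Proof.* (a) The absorptions split the chain into at most $R+1\le zL$ phases. Each phase has at most $3z$ low buyers with nonempty choices, at most one high buyer, and at most $4z$ chosen items. Every other reached buyer wants only sets that meet $E\setminus E_q$, a chosen set, or the decoded backup. At most $2zL$ buyers are inactive. By (W2), the weight is at most $8z^2L+4zL+8z\le\theta/5$.

A backup has at most $3z$ bidders. So the prefix of reserves has weight at most $3z(3zL+1)+2zL\le\theta/5$.

(b) Only the case where the string is the entire code of a good incomplete backup needs an argument. Append the first later active reserve who wants a subset of $E_q$ disjoint from the backup, together with that subset. By (W2), the skipped reserves have $W\le2zL+7z\le3zL$, so the result is a good backup. If no such reserve existed, the active reserves would have $W\le(3z+1)(3zL+1)\le\theta/5$. ∎

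### 3.5 Locality and types of rounds

Let $N=N(v)$ be the union of:

* $N_0$ and, if there is a seed, $I_1,I_2,I_3$;
* the members of the plans in $\Gamma(B)$, for each $B\in\{\mathrm{pre}(A,2T),I_1,I_2,I_3\}$ with $w(B)\ge2T$.

**Lemma 4.**

(a) $W(N)\le9T$. The set $N$ contains $A_0$, all list members, and all sets $\mathrm{pre}(U_q,\theta)$ and $\mathrm{pre}(D_q,\theta)$. In particular, it contains all reached buyers and all bidders of backups.

(b) $N$ is determined by the seed and by $w$ on subsets of $N$. The list is determined by $w$ and $w^+$ on subsets of $N$ and by which bidders of $N$ are high.

(c) Changing valuations outside $N$ changes none of the following: $N$, the list, whether it fires, the seed, openness, the backups, viability, and the chains.

*Proof.* (a) By (2), $W(N)\le4(2T+2)+6L(2\theta+2)+8zL\le9T$. List members lie in $N$ by Lemma 2(a), or because $N=A$. Since $W(A_0)\le3z+2$, the prefixes of $U_q$ and $D_q$ lie in $N_0$. Now apply Lemma 3(a).

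(b) Each prefix and each family $\Gamma(B)$ in the definition of $N$ is determined by $w$ on subsets of $N$.

For the list, assume $N\ne A$. Then $w(\mathrm{pre}(A,2T))\ge2T$, so (S2) always holds. For each class $C$, either $A\cap C\subseteq N$ or $w(N\cap C)\ge2\theta$. In the second case $C$ cannot witness (S3). Finally, the test that empties the list takes place inside $N_0$.

(c) This follows from (a), (b) and the definitions. ∎

For a set $K$ of bidders, let $v^K$ be the profile in which each bidder of $K$ is replaced by a bidder with value $4P$ for $M$ and 0 for every other set. Write $v^j$ for $v^{\{j\}}$.

The *type* of the round is the first of the following that applies.

1. **List.** The list fires. Let $K$ be its set of members.
2. **Backup.** The chain of an open group has a closer, and $s$ is the code of a complete backup. Let $K$ be the bidders of that backup.
3. **Sale.** The chain of some open group absorbs every high bidder of $N$ and ends with a viable string.
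4. **Default.** $g(N)>Q$.
5. **Idle.** None of the above.

In the last three types put $K=\emptyset$. The round *removes* the set $Z=Z(v)=N(v^K)$.

By Lemma 4(a) and (W3), each $Z'\in\{Z(v),Z(v^j)\}$ has $W(Z')\le9T$ at the profile $v$. So (1) gives
$$F_P(Z')\le10T\max\{P,g(Z')\}.\tag{3}$$

**Lemma 5.**

(a) In a backup round exactly one group is open. Changing the valuations of $K$ changes neither the type, nor that group's chain, nor $K$, nor $Z$.

(b) In any round, changing valuations outside $Z$ changes neither the type nor $Z$. In a sale round it does not change the open groups or their chains.

*Proof.* (a) The third condition for openness shows that no other group is open.

The condition defining a backup round forces the list to be empty. Indeed, the $R$ absorbed bidders and the closer are active, so they are not in $J^*$. They lie in a prefix of their class in $A$ of weight at most $\theta/5+3z+2<\theta$. So they lie in $\mathrm{Reg}(A\setminus J^*,T,\theta)$.

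The bidders of $K$ influence neither their group's openness, nor its chain, nor the fact that $s$ encodes a complete backup. The claim follows.

(b) If $K=\emptyset$, use Lemma 4(c). Otherwise $v^K$ has the same type and the same $K$ as $v$, by (a) or Lemma 2(b). In particular $K\subseteq Z$. Apply Lemma 4(c) to $v^K$. Then restore the valuations of $K$, using (a) or Lemma 2(b) again. ∎

**Lemma 6.**

(a) An idle round has $Z=A$, $g(A)\le Q$ and $F_P(A)\le8TP$.

(b) If $g(A)\le Q$ and $F_P(A)<TP$, the round is idle.

*Proof.* (a) We have $g(N)\le Q$. If there is no seed, (W2) gives $w(A_0)\le2z$, so $A_0=A$. If there is a seed, no group is large, since otherwise some group would be open and the round would be a sale. In both cases $N=A$ and $W(A)\le7T$. Apply (1).

(b) By (1), $W(A)<T$. So no family is self-supporting and no group is large. ∎

## 4. The mechanism

### The sequence of rounds

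The first round contains all bidders and all items. It has $P=2Q$, where $Q>0$ is smaller than every positive element of $\mathcal V$. The mechanism ends at the first idle round, which allocates nothing.

A sale round *holds* the final sets $O\cup Y$ of the chains of its open groups. These contain at most $10z$ items. Other rounds hold nothing. Let $E'$ be $M$ minus the items held in the last 12 rounds, including the current one.

After a sale round, the next round is $(A\setminus Z,E',P,2P)$.

A list, backup or default round is *$t$-quiet*, for an integer $t\ge0$, if the round
$$(A\setminus Z,\ E',\ 64^tP,\ 64^{t+1}P)\tag{4}$$
is idle. By Lemma 6, a $t$-quiet round is also $(t+1)$-quiet. The next round is (4) with
$$t=\tau:=\max\{t_0,\lfloor\log_{64}(g(Z)/P)\rfloor\},$$
where $t_0=1$ in a list round and $t_0=0$ otherwise.

Every non-idle round removes a bidder, so there are at most $n+1$ rounds.

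### Offers

A buyer $j$ reached by the chain of an open group *has an offer* if:

* **(O1)** every other high bidder of $A$ was absorbed by this chain before $j$ was reached;
* **(O2)** $s\ell_j$ is viable, where $s$ is the string when $j$ is reached (if $|s|=R$, we require instead that $s$ is viable);
* **(O3)** at the profile $v^j$, the round is not a list round and is 0-quiet.

At $v^j$, bidder $j$ is high, lies in $N$ and is not absorbed. So that round is neither a sale nor idle, and (O3) makes sense. Whether $j$ has an offer does not depend on $v_j$.

### Allocation rules

Call a list round *regular* if it is 1-quiet and $Z\setminus K$ contains no huge bidder. Call a backup round *regular* if it is 0-quiet, the closer is not huge, and the only high bidders in $Z\setminus K$ are the closer and the absorbed bidders.

**Rule 1 (any round).** A bidder $j$ with an offer buys $M$ at price $2P$ if $g_j-2P>u_j$. Otherwise he buys $O_j$ at price $p|O_j|$.

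**Rule 2 (regular list round).** Run $\mathrm{VCG}(\Sigma,Q)$.

**Rule 3 (regular backup round).** Let block 1 be the shortest initial segment of the backup with at least $z$ items, and let block 2 be the rest. Each block has at least $z$ items, so a good block has value more than $P$.

* If block 2 is good and the closer is tame, run $\mathrm{VCG}(\{\text{block 1}\},P)$.
* If all bidders of block 1 are low but block 1 is not good, run $\mathrm{VCG}(\{\text{block 2}\},P)$.
* If nothing is sold in these two steps, give $M$ to $\mathrm{top}(K)$ if he is high, and to the closer otherwise.

**Rule 4 (default round, or non-regular list or backup round).** If the round is $\tau$-quiet, give $M$ to one bidder. This is $\mathrm{top}(Z)$ if he is huge or low, and the last high bidder of $Z$ otherwise.

If Rule 3 or 4 selects a bidder who has an offer, Rule 1 applies to him instead. Any other bidder who receives $M$ from Rule 4 or from the last step of Rule 3 pays his *threshold*. This is the least $g_i\in\mathcal V$ with which he would receive $M$.

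Only bidders of $Z$ receive items. For a bidder $j$ with an offer, this follows from $j\in Z(v^j)$ and Lemma 5(b).

## 5. Feasibility

**Lemma 7.** Suppose that some bidder $j$ has an offer and no bidder of $A$ is huge. Then every round on a subset of $A$ with parameters $Q'\ge3P$ and $P'\ge64^2P$ is idle.

*Proof.* Split $A$ into $Z(v^j)$ and its complement. By (3), (O3) and Lemma 6(a),
$$F_{64P}(A)\le30TP+512TP<64^2TP.$$
Apply Lemma 6(b). ∎

**Lemma 8.** The sets allocated within one round are disjoint. If a round other than a sale allocates anything, the next round is idle.

*Proof.* Suppose first that nobody has an offer. At most one of Rules 2–4 applies, and each allocates only in a $\tau$-quiet round. If both auctions of Rule 3 run, then all of $K$ is low, so each auction sells at most its own block.

Next suppose that a bidder $j$ with an offer is high and not absorbed. By (O1), nobody else has an offer, $j$ is the last high bidder, and no other bidder is huge. The round has the same type and the same $Z$ as at $v^j$. So it is a 0-quiet default or backup round. In a backup round, $j$ is the closer and both blocks are good by (O2).

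* If $j$ is not tame, no VCG auction runs, and Rule 3 or 4 selects $j$. Nobody else receives anything.
* If $j$ is tame, he is the closer of a regular backup round and buys $O_j$. The only other sets sold are those of block 1, which $O_j$ avoids.

In the remaining case, every bidder with an offer is low or absorbed, and so buys $O_j$. By (O1) and (O2), no bidder is huge and the round is a sale or a list round. Within one chain, only the last absorbed bidder and the low buyers after him can have offers. Their choices are disjoint and lie in the final $O\cup Y$. If two groups have offers, they are groups 2 and 3, and there is no high bidder. Then $E_3$ avoids the choices of group 2.

If this is a list round, it is regular by Lemma 7. Since $\Sigma\subseteq\Gamma_q$ for each open group $q$, all list members have $g_i\le Q$. So VCG selects a plan of $\Sigma$, and its items lie outside $E_q$. ∎

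It remains to compare a sale round that has an offer with the later rounds. All high bidders of the sale round lie in $Z$, so all later bidders have $g_i\le P$. Later rounds have $Q'\ge P$, and the rules award the bundle $M$ only to a bidder with $g_i>Q'$. Hence later rounds allocate only within their own item sets.

The next 12 item sets exclude the held items. The 12th later round, if it is reached, is idle by Lemma 7. So the overall allocation is feasible.

## 6. Truthfulness

Fix a bidder $i$ and the other reports. By Lemma 5(b), whether a round removes $i$ does not depend on his report. If it does not remove him, the next round does not depend on his report either. So the round $(A,E,Q,P)$ that removes him is fixed, and it is the only round in which he can receive items.

Each of the first three cases below holds for all of his reports or for none. This follows from the definition of an offer, Lemma 2(b) and Lemma 5(a), respectively.

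We say that $i$ *faces a threshold* if he always receives $M$ or nothing, and winning with one report implies winning with every report whose $g_i$ is at least as large. Threshold payments are then truthful.

**Case 1: $i$ has an offer.** His free items do not depend on his report. Rule 1 gives him his best option from a fixed menu that includes the empty set at price 0.

**Case 2: $i$ is a list member.** If the list does not fire, then $g_i\le Q$ and he receives nothing. All reports that make it fire give the same $Z$, and the round is regular for all of them or for none. If it is regular, he faces exactly $\mathrm{VCG}(\Sigma,Q)$.

Otherwise we use the following fact:
$$\text{a non-regular list round that is $\tau$-quiet has a huge bidder in $Z$.}\tag{5}$$
Indeed, without a huge bidder we would have $\tau=1$, and the round would be regular. So $i$ wins exactly when he is huge, he is $\mathrm{top}(Z)$, and the round is $\tau$-quiet. He faces a threshold.

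**Case 3: $i\in K$ in a backup round.** Regularity does not depend on his report. If the round is not regular, $Z$ is fixed and contains other high bidders, and Rule 4 gives him a threshold.

If it is regular, whether his block's auction runs does not depend on his report. If that auction runs, he faces exactly that auction, because it sells nothing only when he is low. If it does not run, a high report also stops the other auction. He then wins $M$ exactly when he is high and is $\mathrm{top}(K)$, which is a threshold.

**Case 4: all other bidders.** Now $i$ can only receive $M$, from Rule 4 or as the closer in Rule 3. We show that he faces a threshold. By (W3), all high reports give the same $N$, list and open groups. They also give the same chains up to the moment he is reached.

*Suppose he wins with a huge report.* He is not tame under any huge report. So all huge reports give the same type and the same $Z$, and Rule 4 applies. He wins exactly when he is $\mathrm{top}(Z)$ and the round is $\tau$-quiet. Both conditions are monotone in $g_i$.

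*Suppose he wins with $P<g_i\le3P$.* Then $Z$ has no huge bidder. By (5), the round is not a list round, so it is 0-quiet. Hence all high bidders of $A$ lie in $Z$. We show that he wins with every high report.

* Suppose he wins as the closer in Rule 3. If both blocks were good, he would have an offer. If only block 2 were good, its auction would run and sell, since all of $K$ is low. So block 2 is not good, and Rule 3 does not depend on his tameness. He therefore wins with every high report that is not huge. With a huge report he wins by Rule 4.
* Suppose he wins by Rule 4. Then he is the last high bidder of $A$. No closer can come after him, so being a backup round does not depend on which high report he makes.

  No high report makes the round a sale. If one did, he would be absorbed after all other high bidders, with a viable resulting string. This gives (O1) and (O2). At $v^i$ the round would be a default round with the same $Z$, which gives (O3). So he would have an offer.

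  Hence the type and $Z$ are the same for all high reports, Rule 4 applies to all of them, and he wins.

*Suppose he wins with a low report.* Then $Z$ contains no high bidder. The round is a 0-quiet default round, $i=\mathrm{top}(N)$, and $g_i>Q$. No group is open, since otherwise the round would be a sale.

Take any report whose $g_i$ is at least as large. The seed ignores him, and $w$ is unchanged on subsets of $N$. So $N$ is unchanged and still no group is open. If the new report is low, the list is unchanged by Lemma 4(b). If it is high, the list can only shrink by Lemma 2(c), which applies because $w(A)\ge2T$ or $N=A$. In both cases the list does not fire. The round is a default round with the same $Z$, and he wins.

This proves truthfulness. Every payment is a menu price, a Clarke payment or a threshold, which gives the stated properties of the payments.

## 7. Welfare

If the first round is idle, all values are zero. Assume it is not.

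**Lemma 9.** The last non-idle round obtains welfare $\Omega(\max\{P,g(Z)\})$.

*Proof.* Recall that $Q\ge P/64$. A bidder with an offer who is selected by Rule 3 or 4 is not tame, by the proof of Lemma 8. He either buys $M$, or has $g_j>3P$ and $u_j\ge g_j-2P\ge g_j/3$. So the override by Rule 1 loses at most a factor of 3.

Rule 2 obtains at least $\max\{Q,g(K)\}$. Rule 3 obtains at least $\max\{P,g(K)\}$, because one block's auction runs only when the other block is all low. In both cases $g(Z\setminus K)\le3P$. Under Rule 4 the round is $\tau$-quiet, and the winner has $g_i\ge\max\{Q,g(Z)/3\}$.

It remains to treat a sale round, where $g(Z)\le3P$. Let $q$ be a group that makes it a sale. Since the next round is idle, all high bidders of $A$ lie in $Z$. They are all absorbed by the chain of $q$, so there are at most $R$ of them. Hence $\Sigma=\Sigma^*$.

The seed has value more than $P$ and the list does not fire, so $\{\sigma\}$ is not self-supporting. Since $w(A)\ge2T$, it must fail (S3). So every class of $\sigma$ has $W\ge\theta$ within $A$. After removing $A_0$ and the inactive bidders, the active buyers and the active reserves of group $q$ each have $W\ge\theta/2$.

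By Lemma 3(a), the chain does not run out of buyers. So it stops with $|Y|\ge3z$. Among the buyers reached after all absorptions, those with label 0 choose at least $z$ items, and so do those with label 1. All of them satisfy (O1). For at least one label they satisfy (O2). This follows from Lemma 3(b), or is immediate if $|s|=R$.

Let $j$ be such a buyer. We check (O3). He is not a list member, so by Lemma 2(c) the list does not fire at $v^j$. The set $Z(v^j)$ contains $j$ and all absorbed bidders, so every bidder outside it has $g_i\le P$. By (3) and Lemma 6(a),
$$F_{64P}(A)\le F_P(Z)+F_{2P}(A\setminus Z)\le30TP+16TP<64TP.$$
By Lemma 6(b), the round at $v^j$ is 0-quiet.

Thus all these buyers have offers. They buy at least $z$ items at price $p$ each, so the welfare is at least $P$. ∎

Number the rounds $1,\dots,k$, with parameters $P_r$ and removed sets $Z_r$. By Lemma 6(a), the sets $Z_r$ partition the bidders. For $r<k$ we have $P_{r+1}\ge2P_r$ and $g(Z_r)\le2P_{r+1}$. Also $g(Z_k)\le P_k$. By (3),
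$$\mathrm{OPT}\le\sum_{r=1}^k\Big(F_{P_r}(Z_r)+\frac{mP_r}{z}\Big)=O\Big(\Big(T+\frac mz\Big)P_k\Big).$$
Since $P_k\le64^2\max\{P_{k-1},g(Z_{k-1})\}$, Lemma 9 shows that the welfare is $\Omega(P_k)$. The approximation ratio is therefore
$$O(T+m/z)=O(z^2\lambda^2+m/z)=O\big((m\lambda)^{2/3}\big).$$

## 8. Communication

All bidders first announce $g_i$. Each of the following tasks then takes polynomial communication.

* **Weights.** The linear program for $W(B)$ has at most $m+n$ constraints, and its objective coefficients are multiples of $1/m$. Each bidder can report a violated dual constraint. The ellipsoid method therefore finds an exact optimal solution with polynomial communication [GLS88], as in [NS06].
* **The families $\Gamma(B)$.** By the proof of (2), an optimal solution for $W(B)$ publicly identifies at most $L$ candidate plans. Test the classes of each. This also gives the sets $\mathrm{Reg}$.
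* **The list.** If $w(A)<T$, then $\Sigma^*$ is empty. Otherwise start from $\Gamma(A)$, and repeatedly delete a plan that violates (S3) with respect to the current members. No plan of $\Sigma^*$ is ever deleted. The remaining family equals $\Sigma^*$ if it satisfies (S2). If it does not, no subfamily does, and $\Sigma^*$ is empty.
* **The seed and the chains.** Each bidder involved announces one set and its value.
* **Viability.** Parse the completed pairs of the string and check them, together with any padding. If a pair is unfinished, ask each reserve who may come next whether he has a wanted set that completes it.
* **VCG.** Each auction has polynomially many explicit outcomes.

So the type of a round and its set $Z$ can be computed with polynomial communication. Offers and quietness require $O(n)$ further such computations per round. There is no recursion, because the type of a round does not refer to other rounds. There are at most $n+1$ rounds. The threshold payment is found by binary search over $\mathcal V$, with $O(\log|\mathcal V|)$ further runs of the allocation rule. This completes the proof of the theorem. ∎
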